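# Efficient importance sampling for binary contingency tables with arbitrary margins

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanchet (2009) proved that a sequential importance sampler counts the $m\times n$ binary tables with given margins and $d$ ones in $O(d^3\varepsilon^{-2}\log\delta^{-1})$ operations, with relative error $\varepsilon$ and confidence $1-\delta$, provided that the row sums are bounded and the column sums obey two growth conditions. We remove every condition on the margins and lower the exponent. For all feasible margins we construct an unbiased importance sampling estimator whose coefficient of variation is bounded by an absolute constant. Including its tuning, it solves the counting problem in $O(d\min(m,n)\,\varepsilon^{-2}\log\delta^{-1})$ operations, up to a fixed power of $\log d$. It also yields almost uniform samples. The proof combines a star–mesh inequality for pairs of tables with a locality property of the sorted row sums, and needs no mixing time bound.

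## 1. Introduction

This paper concerns the cost of counting by importance sampling. Given positive integers $\mathbf r=(r_1,\dots,r_m)$ and $\mathbf c=(c_1,\dots,c_n)$ with common total $d$, let $\mu=\mu(\mathbf r,\mathbf c)$ be the number of solutions of
$$\sum_j x_{ij}=r_i,\qquad \sum_i x_{ij}=c_j,\qquad x_{ij}\in\{0,1\}.$$
The margins are *feasible* if $\mu>0$.

Chen, Diaconis, Holmes and Liu (2005) estimate $\mu$ by filling the table one column at a time. Blanchet (2009, Theorem 2) showed that one of their estimators has a bounded coefficient of variation when
$$\max r_i=O(1),\qquad \max c_j=o(d^{1/2}),\qquad \sum c_j^2=O(d).$$
This gives a cost of $O(d^3\varepsilon^{-2}\delta^{-1})$. He replaced $\delta^{-1}$ by $\log\delta^{-1}$ when $\max c_j=o(d^{1/4-\delta_0})$. Samplers of this kind can take exponential time on other margins [Bezáková et al. (2012)]. Later proposals do much better in experiments [Harrison and Miller (2013), R. Chen et al. (2026)], but we know of no guarantee for them that covers all margins.

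Our main result, Theorem 2, gives a bounded coefficient of variation for **all feasible margins**, at a total cost of
$$\tilde O\big(d\min(m,n)\,\varepsilon^{-2}\log\delta^{-1}\big).$$
Here $\tilde O$ hides a fixed power of $\log d$. At fixed accuracy the cost is always $\tilde O(d^2)$, and it is $\tilde O(n^3)$ for $n\times n$ tables.

The sampler differs from the one Blanchet analyzed. We draw all columns independently from a tilted law. We then gradually impose a quadratic penalty on the errors in the row sums, while single ones move within their columns. This is annealed importance sampling [Jarzynski (1997), Neal (2001)]. There are two things to prove. The first is that the weight has small variance once a suitable tilt is known. The second is that such a tilt can be found at the same cost, which we do by divide and conquer on the sorted rows.

Polynomial algorithms for arbitrary margins go back to Jerrum, Sinclair and Vigoda (2004). The direct algorithm of Bezáková, Bhatnagar and Vigoda (2007) takes $\tilde O((mn)^2d^3\Delta)$ operations, where $\Delta$ is the largest margin. The cubic algorithm for the permanent of Chen, Guo, Vigoda and Yang (2026), applied through Tutte's reduction, takes $\tilde O((mn)^3)$. For dense square tables these bounds are $\tilde O(n^{11})$ and $\tilde O(n^6)$.

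Fu, Qin and Wang (2026) proved that the two-row heat-bath chain has spectral gap at least $\binom m2^{-1}$ for all margins. Their bound amounts to $O(dm)$ operations for a single relaxation time, which up to logarithms is the cost of our entire count. For sufficiently sparse margins, including Blanchet's, there are specialized methods faster than ours [Blanchet and Stauffer (2013), Arman, Gao and Wormald (2021)].

Several of our tools have precedents. Guo, Tao and Chen (2025) and He et al. (2026) control annealing through the transport cost of the path of distributions. Chen, Vigoda and Yang (2026) use Poincaré inequalities restricted to the observables being estimated. Our speeds are learned in the manner of the hole weights of Jerrum, Sinclair and Vigoda (2004). Decomposing two configurations by local pairings is the winding method of McQuillan (2013), which Dyer et al. (2021) applied to quadratic degree penalties. Our vertex elimination is analogous to the randomized Gaussian elimination of Kyng and Sachdeva (2016). The convex program for the tilt is a constrained version of those in Barvinok (2010) and Gurvits (2015).

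Section 2 introduces the distributions and the dynamics. Section 3 constructs the tilt and states the algorithm. Section 4 relates moment bounds to complexity. Section 5 states and proves the main theorem.

## 2. Counting, rare events and annealing

*Notational convention.* By transposing and sorting we assume $2\le m\le n\le d$ and $r_1\ge\dots\ge r_m$; the case $m=1$ is trivial. The margins are feasible. The letter $C$ denotes absolute constants, $|\cdot|$ is the Euclidean norm, and $e_v$ is a unit vector. An *operation* is an arithmetic operation or comparison on real numbers, an evaluation of $\exp$ or $\log$, or a draw of a uniform random number.

### 2.1. Blocks and defects

Let $\mathcal X$ be the set of binary tables with column sums $\mathbf c$. Having the correct row sums is a rare event in $\mathcal X$. We also need coarser versions of this event.

Let $U$ be an interval of at least two rows. Its *blocks* are the single rows of $U$, the set of all rows above $U$, and the set of all rows below $U$. Empty blocks are omitted, and the others are numbered $1,\dots,q$ from the top. Write $v(i)$ for the block containing row $i$, and $R_v(X)$ for the number of ones of $X$ in block $v$. The *defect* of $X$ is the vector $k=k(X)$ with
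$$k_v=R_v(X)-\sum_{i\in v}r_i .$$
It satisfies $\sum_v k_v=0$, $|k|_\infty\le d$, $|k|_1\le2d$ and $|k|^2\le 2d^2$.

Let $N(k)=N_U(k)$ count the tables in $\mathcal X$ with defect $k$. Then $N_U(0)\ge\mu$, with equality when $U$ contains all rows.

### 2.2. The tilted distributions

For a *tilt* $\theta\in\mathbb R^q$ and $\beta\ge0$, put
$$w^\beta(X)=e^{\theta\cdot k-\beta|k|^2},\qquad Z(\beta)=\sum_{X\in\mathcal X}w^\beta(X),\qquad \pi^\beta=w^\beta/Z(\beta).$$
Tables with zero defect have weight one. Under $\pi^0$ the columns are independent, and
$$Z(0)=\prod_i x_i^{-r_i}\prod_j\sigma_{c_j}(x),\qquad x_i=e^{\theta_{v(i)}},\tag{1}$$
where $\sigma_h$ is the $h$th elementary symmetric polynomial. We also define
$$A_v(\beta)=E_{\pi^\beta}\,e^{2\beta k_v}.$$

### 2.3. The dynamics

Fix positive *speeds* $g_1,\dots,g_q$, and let $y_i=g_{v(i)}x_i$. Each one in block $v$ is removed at rate $g_ve^{2\beta k_v(X)}$. It is immediately put back in an empty cell of the same column, possibly its old cell, with row $i$ chosen with probability proportional to $y_i$. Every such event is called a *jump*. The total jump rate is
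$$J(X)=\sum_vR_v(X)\,g_ve^{2\beta k_v(X)}.$$

For a one in row $i$ of block $v$,
$$w^\beta(X)\,g_ve^{2\beta k_v}=y_i\exp\{\theta\cdot(k-e_v)-\beta|k-e_v|^2+\beta\}.$$
The exponential depends only on the table left after the removal. Hence the generator $\mathcal L$ is reversible for $\pi^\beta$, and its Dirichlet form is
$$\mathcal E(f)=-E_{\pi^\beta}[f\mathcal Lf]=\sum_vE_{\pi^\beta}\big[g_ve^{2\beta k_v}\,\Gamma_v\big],\qquad 
\Gamma_v(X)=\sum_{o}\big(f(X)-\bar f(X-o)\big)^2.\tag{2}$$
Here $o$ runs over the ones of $X$ in block $v$, and $\bar f(X-o)$ is the mean of $f$ after $o$ is removed and put back. We shall choose $g_v$ close to $1/A_v(\beta)$.

## 3. Choosing the change of measure and algorithm design

For blocks $a,b$, let
$$Q_U(a,b)=N_U(e_b-e_a)/N_U(0).$$
Call a tilt *$B$-balanced* for $U$ if
$$Q_U(a,b)\le e^{B+\theta_a-\theta_b}\qquad\text{for all }a,b.$$
Balanced tilts can be assembled from those of smaller intervals. The proofs of the next two results are at the end of the section.

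**Theorem 1.**

(i) *If $|U|=2$, the zero tilt is $(6\log d)$-balanced.*

(ii) *Let $U=[i_1,i_2]$, $U_1=[i_1,z]$ and $U_2=[z,i_2]$, where $i_1<z<i_2$. From $B$-balanced tilts for $U_1$ and $U_2$, one can compute a $(2B+C\log d)$-balanced tilt for $U$ in $O(|U|)$ operations.*

We also need a lower bound on the probability of zero defect under $\pi^0$. Let $K_U$ be two plus the number of distinct row sums in $U$.

**Proposition 1.** *Let $B=O(\log d)$. From a $B$-balanced tilt one can compute, with probability at least $1-\delta$, an $O(\log d)$-balanced tilt for which $Z(0)\le d^{O(q)}N(0)$. The expected cost is $\tilde O(K_U^2m\log\delta^{-1})$.*

Put $H=C_0\log d$. Call a tilt *admissible* if
$$\text{it is $(H/10)$-balanced and }\ Z(0)\le e^{qH}N(0).\tag{3}$$
The absolute constant $C_0$ is taken large. In particular, Proposition 1 is to produce an admissible tilt from the output of Theorem 1(i), or of Theorem 1(ii) with $B=3$.

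The annealing schedule is
$$\beta_0=\frac1{2d^2},\qquad \beta_{l+1}=\min\Big\{H,\Big(1+\frac1{8H}\Big)\beta_l\Big\}.$$
It reaches $\beta_S=H$ after $S=O(H\log d)$ stages. For a moment order $p\ge2$ and a large absolute constant $C_1$, set
$$T=C_1pqS,\qquad \lambda=\frac1{dST}.$$

**Algorithm 1.** The input is $U$, $\theta$, $p$ and speed vectors $g^{(0)},\dots,g^{(S-1)}$.

*Step 1.* Draw $X$ from $\pi^0$ and set $W\leftarrow Z(0)e^{-\beta_0|k(X)|^2}$.

*Step 2.* For $l=0,\dots,S-1$, run the dynamics with speeds $g^{(l)}$ for time $T$, while $\beta$ increases linearly from $\beta_l$ to $\beta_{l+1}$. Between jumps, let $\dot W=-\dot\beta\,|k(X)|^2W$. At each jump, with probability $\lambda$ set $W\leftarrow0$ and go to Step 3; otherwise set $W\leftarrow W/(1-\lambda)$.

*Step 3.* Output $X$ and $L=W\,1\{k(X)=0\}$.

The random termination is the classical Russian roulette. It bounds the cost without introducing bias.

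**Lemma 1.** *For any tilt and any positive speeds,*
$$E[W_t;X_t=X]=w^{\beta(t)}(X)\qquad(X\in\mathcal X).\tag{4}$$
*In particular $EL=N(0)$. Algorithm 1 takes $O(p\,dq\log^6d)$ expected operations.*

*Proof.* Termination and the factor $1/(1-\lambda)$ cancel in expectation. So the left side of (4), viewed as a row vector $h_t$, solves $\dot h_t=h_t\mathcal L-\dot\beta|k|^2h_t$. The right side solves the same equation because $w^\beta\mathcal L=0$. The two agree at time zero.

For Step 1, tabulate $\sigma_h$ for $h\le m$ on the rows of blocks $v,\dots,q$, for every $v\ge2$. The last block is given by binomial coefficients and the others are single rows, so this costs $O(qm)$. In column $j$, draw the number of ones in the first block in $O(c_j)$ operations. Decide the single rows in turn, and choose the occupied cells of the outer blocks uniformly. This computation also gives (1). Its total cost is $O(dq+d\log^2d)$.

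For Step 2, keep a list of the ones in each block. Keep also the prefix sums of $y$ and, for each column, a balanced search tree of its occupied rows with partial sums of $y$. A jump then costs $O(\log^2d)$ by binary search.

Each block has a clock of intensity $R_vg_ve^{2\beta(t)k_v}$. Its integral can be inverted explicitly, since $\beta(t)$ is linear. The clocks are kept in a heap, and a jump resets at most two of them. All structures are rebuilt once per stage at cost $O(d\log d)$. Finally, the expected number of jumps is at most $1/\lambda=O(p\,dq\log^4d)$. ∎

We now prepare the two pending proofs. A *move* shifts a one to an empty cell in its column. Moves are reversible, and at most $d^{2j}$ tables lie within $j$ moves of a given table. Sorting the rows gives the following fact.

> **Downward move.** If $a<b$, $k_a\ge0\ge k_b$ and $k_a>k_b$, then some move changes the defect by $e_b-e_a$.

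Indeed, some row of block $a$ then has more ones than some row of block $b$.

For $X,Y\in\mathcal X$, call a cell *positive* if $X-Y=1$ there and *negative* if $X-Y=-1$. Fix disjoint sets of rows, called *junctions*. A *pairing* consists of a perfect matching between the positive and negative cells in each column, together with a maximum matching between the positive and negative cells in each junction.

These links form cycles and paths. Each path starts at a positive cell and ends at a negative cell, and its first and last links lie in columns. A junction contains exactly as many starts as its surplus of positive cells, or as many ends as its surplus of negative cells. *Exchanging* a path means swapping the entries of $X$ and $Y$ along it. This preserves the column sums.

**Lemma 2.** *Let $\mathcal A,\mathcal C\subset\mathcal X^2$. Suppose that, for each pair in $\mathcal A$ and each of its pairings, one can exchange at most $j$ paths and obtain a pair in $\mathcal C$. Then $|\mathcal A|\le(2d+1)^{2j}|\mathcal C|$.*

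*Proof.* Divide a unit mass for each $(X,Y)\in\mathcal A$ equally among its pairings. Send each share to the resulting pair $(X',Y')$, labelled by the set $F$ of first and last cells of the exchanged paths. Given $(X',Y')$, there are at most $(2d+1)^{2j}$ labels.

The column matchings remain valid for $(X',Y')$. The junction matchings are maximum matchings for the signs of $X'-Y'$ with those in $F$ reversed. For these signs, each junction has its original numbers of positive and negative cells. So the number of pairings compatible with $(X',Y',F)$ equals the number of pairings of $(X,Y)$. Each compatible pairing determines $(X,Y)$. Thus every labelled pair receives mass at most one. ∎

*Proof of Theorem 1.* (i) Let $X$ have defect $e_b-e_a\ne0$, and let $Y$ have defect zero. Match positive with negative cells in each column. Regard each matched pair as an arc from the block of the positive cell to the block of the negative cell. Out-degree minus in-degree equals $e_b-e_a$, so there is a directed path from $b$ to $a$. As $q\le4$, it can be chosen with at most three arcs. The corresponding moves give $X$ defect zero. Hence $Q_U(a,b)\le d^6$.

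(ii) Write $z$ also for the block of row $z$. The blocks of $U$ at or above $z$ are blocks of $U_1$, and those at or below $z$ are blocks of $U_2$. We first show that
$$Q_U(a,b)\le d^{C}Q_{U_1}(a,b)\quad(a,b\le z),\qquad Q_U(a,b)\le d^{C}Q_{U_2}(a,b)\quad(a,b\ge z).\tag{5}$$

Let $a,b\le z$ be distinct. Take $X$ with defect $e_b-e_a$ for $U$, and $Y$ with defect zero for $U_1$. Use the blocks at or above $z$ as junctions. Exactly one path starts in $b$, exactly one ends in $a$, and no other start or end lies in a junction. Exchange these paths, or the single path if they coincide. Then $Y$ has defect $e_b-e_a$ for $U_1$.

If the paths coincide, $X$ now has defect zero. Otherwise the first path ends below $z$ and the second starts below $z$. Undo the last link of the first path in $X$ only. This is one move, and it leaves $X$ with defect $e_h-e_{h'}$, where $h\le z<h'$. A downward move makes the defect zero. Lemma 2 therefore gives
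$$N_U(e_b-e_a)\,N_{U_1}(0)\le(2d+1)^4d^4\,N_U(0)\,N_{U_1}(e_b-e_a).$$

For the second inequality in (5), use the blocks at or below $z$ as junctions, and undo instead the first link of the path ending in $a$. The defect of $X$ is then $e_h-e_{h'}$ with $h<z\le h'$, and a downward move again applies.

Next let $a$ and $b$ lie strictly on opposite sides of $z$. We claim that
$$Q_U(a,b)\le d^C\big(Q_U(a,z)+1\{a<z\}\big)\big(Q_U(z,b)+1\{z<b\}\big).\tag{6}$$
Take $X$ and $Y$ with defects $e_b-e_a$ and zero for $U$. Use the blocks strictly on the same side of $z$ as $b$ as junctions, and exchange the path starting in $b$. Its last link joins two blocks $h,h'$ with $h\le z\le h'$. By undoing this link in one of the tables, we give $X$ defect $e_h-e_a$ and $Y$ defect $e_b-e_{h'}$.

If $h=a$, then $a<z$ and $X$ has defect zero. Otherwise at most one downward move gives $X$ defect $e_z-e_a$. Likewise, either $h'=b>z$ and $Y$ has defect zero, or at most one downward move gives $Y$ defect $e_b-e_z$. Lemma 2 yields (6).

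Finally, replace each given tilt by its nonincreasing envelope $\bar\theta_a=\max_{b\ge a}\theta_b$. If $a\ne b$ and $b'\ge b$, a downward move shows that $Q(a,b)\le d^2Q(a,b')$. Choosing $b'$ with $\theta_{b'}=\bar\theta_b$, we see that the envelope is $(B+2\log d)$-balanced.

Shift both envelopes so that they vanish at $z$. Use the first on the blocks above $z$ and the second on those below. The resulting tilt is nonincreasing. Inequality (5) gives the required bound for pairs on the same side of $z$. Inequality (6) then gives it for the remaining pairs, because $1\{a<b\}\le e^{\theta_a-\theta_b}$ for a nonincreasing tilt. ∎

**Lemma 3.** *Let $\theta$ be $B$-balanced and put $\Lambda=q(2d+1)^2e^B$. Then, for every defect $k$, block $a$ and integer $j\neq0$,*
$$N(k)e^{\theta\cdot k}\le\Lambda^{|k|_1}N(0),\qquad \pi^\beta(k_a=j)\le\Lambda e^{-2\beta|j|}.$$

*Proof.* Write $M(k)=N(k)e^{\theta\cdot k}$, and suppose $k_a>0$. Take $X,Y$ with defects $k,0$, and use all blocks as junctions. A path starting in $a$ ends in a block $b$ with $k_b<0$. Exchanging it gives defects $k-e_a+e_b$ and $e_a-e_b$. Lemma 2 and balance give
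$$M(k)\le\frac\Lambda q\sum_{b:\,k_b<0}M(k-e_a+e_b).$$
The first claim follows by induction on $|k|_1$. For each term of the sum, $|k|^2-|k-e_a+e_b|^2\ge2k_a$. Multiplying by $e^{-\beta|k|^2}$ and summing over $k$ with $k_a=j$ proves the second claim for $j>0$. For $j<0$, use a path ending in $a$. ∎

*Proof of Proposition 1.* The $B$-balanced tilts form a convex set, invariant under permutations of rows of $U$ with equal sums. By averaging, we may assume that the given tilt $\theta^*$ is constant on such rows. Let $\ell=\log\Lambda=O(\log d)$, with $\Lambda$ as in Lemma 3. We minimize the convex function $\Psi(\theta)=\log Z(0)$ over the box $|\theta-\theta^*|_\infty\le\ell$. Every point of this box is $(B+2\ell)$-balanced.

We first bound the minimum. At a minimizer $\theta$, the gradient $\kappa=E_{\pi^0}k$ satisfies
$$(\theta-\theta^*)\cdot\kappa=-\ell|\kappa|_1 .$$
We use the following bound of Gurvits (2015). Let $P$ be a homogeneous polynomial with nonnegative coefficients that is stable, meaning nonzero whenever all its variables lie in the open upper half-plane. Then the coefficient of $z^\alpha$ in $P$ is at least
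$$\prod_v\frac{\alpha_v^{\alpha_v}e^{-\alpha_v}}{\alpha_v!}\ \inf_{z>0}\frac{P(z)}{z^\alpha}.$$
With $\xi_v=\lceil\kappa_v\rceil-\kappa_v$, take
$$P(z_0,\dots,z_q)=E_{\pi^0}\Big[\prod_{v=1}^q z_v^{R_v}\Big]\prod_{v=1}^q\big(\xi_vz_v+(1-\xi_v)z_0\big).$$
This polynomial is stable because elementary symmetric polynomials are. It is the generating function of a random vector whose mean $\alpha$ is integral. By Jensen's inequality the infimum equals one.

Hence, with $\pi^0$-probability at least $(e\sqrt{2d})^{-q-1}$, each $k_v$ equals $\lceil\kappa_v\rceil$ or $\lceil\kappa_v\rceil-1$. There are at most $2^q$ such defects, and they satisfy $|k-\kappa|_1\le q$. For each of them, Lemma 3 applied to $\theta^*$ gives
$$N(k)e^{\theta\cdot k}\le N(0)e^{\ell|k|_1+(\theta-\theta^*)\cdot k}\le N(0)e^{2\ell q}.$$
Therefore $\min\Psi\le\log N(0)+O(q\log d)$.

It suffices to find the minimum to within one. By convexity and symmetry we may keep $\theta$ constant on rows of $U$ with equal sums, which leaves at most $K_U$ variables. The oscillation of $\Psi$ on the box is at most $4d\ell$. The cutting plane method of Lee, Sidford and Wong (2015) minimizes a convex function on a cube of dimension $K$ to within a fraction $\eta$ of its oscillation, with constant probability. In expectation it uses $O(K\log(K/\eta))$ evaluations of the function and its gradient, and $K^3\log^{O(1)}(K/\eta)$ further operations. We repeat it $O(\log\delta^{-1})$ times and keep the best point.

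To evaluate $\Psi$ and its gradient, let $p_i(h)$ be the $\pi^0$-probability that a column of sum $h$ occupies row $i$. Then $p_i(0)=0$ and
$$\frac{\sigma_h}{\sigma_{h-1}}=\frac1h\sum_ix_i\big(1-p_i(h-1)\big),\qquad p_i(h)=x_i\big(1-p_i(h-1)\big)\frac{\sigma_{h-1}}{\sigma_h}.$$
Grouping equal $x_i$ and equal column sums, one evaluation costs $O(K_Um)$. Since $K_U\le m+2$, the stated cost follows. ∎

## 4. Efficiency and complexity

An unbiased estimator $L$ of $\mu$ is *strongly efficient* if $EL^2\le C\mu^2$ uniformly over the instances. We use two standard consequences of moment bounds.

**Lemma 4.**

(i) *If $L$ is strongly efficient, then $O(\varepsilon^{-2}\log\delta^{-1})$ independent copies determine $\mu$ to relative error $\varepsilon$ with probability at least $1-\delta$.*

(ii) *Suppose that $L\ge0$, that $E[L;X=x]$ is the indicator of a set of size $\mu$, and that $EL^p\le(C\mu)^p$. Let $\eta=Ce^{1-p}<1$ and $eC\mu\le L^*\le3eC\mu$. Accept $X$ with probability $\min(1,L/L^*)$. Then the acceptance probability is at least $(1-\eta)/(3eC)$, and an accepted $X$ is within total variation distance $\eta$ of uniform.*

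*Proof.* For (i), Chebyshev's inequality shows that an average of $O(\varepsilon^{-2})$ copies is accurate with probability $3/4$. Take the median of $O(\log\delta^{-1})$ such averages.

For (ii), each number $E[\min(L,L^*);X=x]$ is at most one. Their sum is at least $\mu-EL^p/(L^*)^{p-1}\ge(1-\eta)\mu$. Both claims follow. ∎

Blanchet obtains the factor $\log\delta^{-1}$ from an exponential moment of $L$. We obtain it from the median, and do not claim an exponential moment.

## 5. Complexity analysis

**Theorem 2.** *Let $(\mathbf r,\mathbf c)$ be any feasible margins, and let $\varepsilon,\delta\in(0,1/2)$.*

(i) *A randomized preprocessing of expected cost $\tilde O(d\min(m,n)\log\delta^{-1})$ produces a tilt and speeds for Algorithm 1. Whatever its outcome, $EL=\mu(\mathbf r,\mathbf c)$, and a replication with parameter $p\geq2$ has expected cost $O(p\,d\min(m,n)\log^6d)$. With probability at least $1-\delta$, the outcome is such that*
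$$EL^p\le\big(C\mu(\mathbf r,\mathbf c)\big)^p$$
*for every choice of the parameter $p$, with $C$ an absolute constant. In particular, the choice $p=2$ is strongly efficient.*

(ii) *The number $\mu(\mathbf r,\mathbf c)$ can be estimated to relative error $\varepsilon$, with probability at least $1-\delta$, in*
$$\tilde O\big(d\min(m,n)\,\varepsilon^{-2}\log\delta^{-1}\big)$$
*operations, preprocessing included.*

(iii) *A table within total variation distance $\delta$ of uniform can be generated in $\tilde O(d\min(m,n)\log\delta^{-1})$ expected operations.*

The analysis rests on the next proposition, which is proved at the end of the section. In it, expectations and the $L^2$ norm $\|\cdot\|$ refer to $\pi^\beta$.

**Proposition 2.** *Let $\theta$ be admissible and $0<\beta\le H$. For every block $a$,*
$$\big|(\log A_a)'(\beta)\big|\le 4H/\beta.\tag{7}$$
*If moreover $1/4\le g_vA_v(\beta)\le4$ for all $v$, then every $f:\mathcal X\to\mathbb R$ satisfies*
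$$E\big[g_ae^{2\beta k_a}f^2\big]\le C\big(\|f\|^2+q\mathcal E(f)\big),\tag{8}$$
$$E\big[Jf^2\big]\le Cd\big(\|f\|^2+q\mathcal E(f)\big),\tag{9}$$
$$\beta\,E\big[(E|k|^2-|k|^2)f^2\big]\le CH\sqrt{q\mathcal E(f)}\,\|f\|+d^{-1}\|f\|^2.\tag{10}$$

Call $g^{(l)}$ *accurate* if $1/2\le g^{(l)}_vA_v(\beta_l)\le2$ for all $v$. The vector $g^{(0)}=(1,\dots,1)$ is accurate, since $2\beta_0|k|_\infty\le1/2$. By (7), $\log A_v$ changes by at most $1/2$ during a stage. So accurate speeds satisfy the hypothesis of Proposition 2 throughout their stage.

To learn the speeds, we use runs that stop after the first $l$ stages and then *pause*. During a pause, the process continues for time $T$ with $\beta=\beta_l$ and speeds $g^{(l-1)}$. Lemma 1 applies unchanged to such runs.

Let $\widehat W_t$ be the weight obtained when terminations are ignored but every jump still contributes the factor $1/(1-\lambda)$. Thus $W_t\le\widehat W_t$. For a block $a$, put
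$$I_a=\frac1T\int_{\text{pause}}g_ae^{2\beta k_a(X_t)}\,dt,$$
with $I_a=0$ if there is no pause.

**Lemma 5.** *If $\theta$ is admissible and $g^{(0)},\dots,g^{(l-1)}$ are accurate, then at the end of a run of $l$ stages, with or without a pause,*
$$E\big[\widehat W^pe^{I_a}\big]\le\big(CZ(\beta_l)\big)^p.$$

*Proof.* Let $\varphi=g_ae^{2\beta k_a}/T$ during the pause, and $\varphi=0$ before it. Define
$$\Phi_t(X)=\frac{E\big[\widehat W_t^{\,p}\exp(\int_0^t\varphi(X_s)\,ds);\,X_t=X\big]}{Z(\beta)^{p-1}\,w^\beta(X)},\qquad\beta=\beta(t).$$
The expectation in the lemma is $Z(\beta)^pE_{\pi^\beta}\Phi_t$. It is therefore enough to show that $\|\Phi_t\|\le e^{Cp}$. Initially,
$$\Phi_0\le(Z(0)/Z(\beta_0))^{p-1}\le e^p.$$

Write $\mathcal L=\mathcal J-J$, where $\mathcal J$ is the matrix of jump rates. Put
$$V=\partial_t\log\pi^\beta=\dot\beta\,(E|k|^2-|k|^2),\qquad \lambda_p=(1-\lambda)^{-p}-1\le4p\lambda.$$
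The forward equation and reversibility give
$$\dot\Phi=\mathcal L\Phi+\lambda_p\mathcal J\Phi+\big((p-1)V+\varphi\big)\Phi.$$
Reversibility also gives $E[\Phi\,\mathcal J\Phi]\le E[J\Phi^2]$. Differentiating both $\Phi$ and the measure, we obtain
$$\frac{d}{dt}\|\Phi\|^2\le-2\mathcal E(\Phi)+2\lambda_pE[J\Phi^2]+(2p-1)E[V\Phi^2]+2E[\varphi\Phi^2].$$

Since $\dot\beta/\beta\le1/(8HT)$, inequalities (9), (10) and (8) bound the last three terms, respectively, by
$$\frac{Cp}{ST}\big(\|\Phi\|^2+q\mathcal E(\Phi)\big),\qquad 
\mathcal E(\Phi)+\Big(\frac{Cp^2q}{T^2}+\frac{Cp}{dHT}\Big)\|\Phi\|^2,\qquad 
\frac{C\,1_{\text{pause}}}T\big(\|\Phi\|^2+q\mathcal E(\Phi)\big).$$
For large $C_1$, the terms containing $\mathcal E(\Phi)$ add up to at most $2\mathcal E(\Phi)$. The run lasts at most $2ST$. Hence $\log\|\Phi\|^2$ increases by at most
$$C\Big(p+\frac{p^2qS}T+\frac{pS}{dH}+1\Big)=O(p).\qquad∎$$

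**Lemma 6.** *Given an admissible tilt, one can compute accurate speeds $g^{(0)},\dots,g^{(S)}$, with probability at least $1-\delta$, in $\tilde O(dq\log\delta^{-1})$ expected operations.*

*Proof.* Suppose that $g^{(0)},\dots,g^{(l-1)}$ are accurate. Make a run of $l$ stages with $p=2$, followed by a pause. By (4) and Lemma 5, the weight at the start of the pause is a strongly efficient estimator of $Z(\beta_l)$. Also,
$$G_a=\frac1T\int_{\text{pause}}W_t\,g_a^{(l-1)}e^{2\beta_lk_a(X_t)}\,dt$$
has mean $Z(\beta_l)g_a^{(l-1)}A_a(\beta_l)\ge Z(\beta_l)/4$. Since $\widehat W_t$ is nondecreasing during the pause,
$$G_a^2\le\widehat W^2I_a^2\le2\widehat W^2e^{I_a}.$$
So $G_a$ is strongly efficient too. All the $G_a$ can be computed in one run: maintain $\int W_t\,dt$, and update $G_a$ only when $k_a$ changes and at the end.

By Lemma 4(i), $O(\log(qS/\delta))$ runs estimate all these means to within ten percent, except with probability $\delta/S$. Their ratios give an accurate $g^{(l)}$. If an estimate is zero, we use speed one. Induction on $l$ completes the proof. ∎

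The learned speeds also improve the tilt. This prevents the errors in Theorem 1 from accumulating. The proof follows that of Proposition 2.

**Lemma 7.** *If $\theta$ is admissible and $g^{(S)}$ is accurate, then the tilt with entries $\theta_v+\log g_v^{(S)}$ is $3$-balanced.*

*Proof of Theorem 2.* Split $[1,m]$ at a middle row, which belongs to both halves. Continue until every interval has two rows. Process the intervals from the leaves of this tree to its root, doing the following at each interval.

1. Obtain an $O(\log d)$-balanced tilt from Theorem 1.
2. Make it admissible by Proposition 1.
3. Learn accurate speeds by Lemma 6.
4. Pass the $3$-balanced tilt of Lemma 7 to the parent.

There are fewer than $2m$ intervals. Allow each randomized step a failure probability $\delta/(4m)$.

The tree has $O(\log m)$ levels, and intervals on one level overlap only in endpoints. On each level, therefore, $\sum_Uq\le4m$. There are at most $\sqrt{2d}$ distinct row sums, so on each level we also have
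$$\sum_U(K_U-3)\le\sqrt{2d},\qquad \sum_UK_U^2\le4d+18m.$$
Thus steps 2 and 3 cost $\tilde O(dm\log\delta^{-1})$ in total. These cost bounds hold even after a failure. At the root, $q=m$ and $N(0)=\mu$.

For an admissible tilt, the constant in Lemma 3 satisfies $2dq\Lambda\le e^{H}$ when $C_0$ is large. Hence
$$\pi^H(k\ne0)\le e^{-H}\le1/2,\qquad\text{so}\qquad Z(H)\le2N(0).\tag{11}$$
Part (i) now follows from Lemmas 1 and 5.

For (ii), apply (i) and Lemma 4(i) with total failure probability $1/8$. Stop the computation if it exceeds eight times the bound on its expected cost. It then succeeds with probability at least $3/4$. Take the median of $O(\log\delta^{-1})$ independent repetitions.

For (iii), use (i) and (ii) to obtain accurate parameters and a value $L^*$ as in Lemma 4(ii), except with probability $\delta/3$. Choose $p=O(\log\delta^{-1})$ so that $\eta\le\delta/3$. Repeat Algorithm 1 until a table is accepted. After $C\log\delta^{-1}$ rejections, return the greedy Gale–Ryser table instead. If the preprocessing succeeded, this happens with probability at most $\delta/3$. The expected number of trials is $O(1+\delta\log\delta^{-1})=O(1)$. ∎

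We have not optimized the constants or the powers of $\log d$, and the bounds do not imply a practical advantage on small tables. We also do not know whether $d\min(m,n)$ can be replaced by $d$ for all margins.

It remains to prove Proposition 2 and Lemma 7. Fix $\beta>0$. For a *shift* $s\in\mathbb Z^q$, put
$$w_s(X)=e^{\theta\cdot k-\beta|k-s|^2}.$$
Let $Z_s$, $\pi_s$ and $E_s$ be the corresponding total weight, law and expectation, and omit a zero shift. Then
$$A_v=e^\beta Z_{e_v}/Z,\qquad \pi_{e_v}=\pi\,e^{2\beta k_v}/A_v,\qquad \mathcal E(f)=\sum_vg_vA_v\,E_{e_v}\Gamma_v.\tag{12}$$

*A product form for the penalty.* Consider sets $\Xi\subset\mathbb Z+\frac12$ that differ from the set of negative half-integers at finitely many points. The *charge* of $\Xi$ is the number of points added minus the number removed. Its *energy* is the sum of the absolute values of these points.

We use the classical bijection behind Jacobi's triple product identity. The sets of charge $j$ are
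$$\{\nu_i-i+j+\tfrac12:\ i\ge1\},$$
where $\nu$ ranges over integer partitions, and the energy of this set is $j^2/2+|\nu|$.

A *decorated table* is a table $X\in\mathcal X$ together with such sets $\Xi_1,\dots,\Xi_q$. Its shift is $k(X)$ minus the vector of charges. Give it the weight
$$\Big(\sum_\nu e^{-2\beta|\nu|}\Big)^{-q}\exp\Big\{\theta\cdot k(X)-2\beta\sum_v\operatorname{energy}(\Xi_v)\Big\}.$$
The decorations of $X$ with shift $s$ have total weight $w_s(X)$.

*Pairs of tables as directed graphs.* Add a vertex $\infty$ to the set of blocks, and put $e_\infty=0$. Let $\tau$ be zero or a unit vector $e_a$. A *state with head $v$* consists of:

- decorated tables $(X,\Xi)$ and $(Y,\Xi')$ with shifts $e_v$ and $\tau-e_v$;
- in each column, a perfect matching between the positive and negative cells of $X-Y$.

Its weight is the product of the two weights, divided by the number of choices of these matchings. The states with head $v$ have total weight $Z_{e_v}Z_{\tau-e_v}$.

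Each state defines a finite directed multigraph. A matched pair of cells gives an arc from the block of the positive cell to the block of the negative cell. Each point of $\Xi_u\setminus\Xi'_u$ gives an arc $\infty\to u$, and each point of $\Xi'_u\setminus\Xi_u$ gives an arc $u\to\infty$. We call these last two kinds *pendant*. When the head is $v$, every block $u$ satisfies
$$\operatorname{outdeg}(u)-\operatorname{indeg}(u)=(2e_v-\tau)_u.\tag{13}$$

To *reverse* an arc is to swap the corresponding two cells, or the corresponding point, between the two decorated tables. Reversing an arc out of the head gives a state of the same weight, whose head is the other end of that arc. It also preserves $X+Y$. Write $X^\gamma$ for the first table after reversing $\gamma$.

Throughout, loops at blocks are deleted from the graph and never reversed. Loops at $\infty$ are kept, and each counts as one arc out of $\infty$.

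Give every arc a resistance $\rho_\gamma$, initially one. For a function $\psi\ge0$ of $X+Y$, define
$$\mathcal D=\frac1{2ZZ_\tau}\sum_{\text{states}}\text{weight}\cdot\psi\sum_{\gamma\text{ out of the head}}\frac{(f(X)-f(X^\gamma))^2}{\rho_\gamma}.$$

*Eliminating a block.* Let $\tau_u=0$, and discard the states with head $u$. By (13), in every other state $u$ has equally many incoming and outgoing arcs, say $D$ of each. Match them in all $D!$ ways, and divide the weight of the state equally among these choices. Replace each matched pair $\gamma,\gamma'$ by their concatenation, with resistance
$$\rho_\gamma+\rho_{\gamma'}-1+1/D.\tag{14}$$
Reversing the new arc means reversing both parts. If $D=0$, simply remove $u$.

After this operation, (13) and the reversal property still hold. For each remaining head, the weights of the original states are preserved as marginals. The sum $\sum_\gamma(\rho_\gamma-1)$ has increased by at most one. So the operation can be repeated, and after $j$ eliminations
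$$\rho_\gamma\ge1,\qquad\sum_\gamma(\rho_\gamma-1)\le j.\tag{15}$$
The bound (15) does not depend on the lengths of the concatenated arcs. This is why Proposition 2 has a factor $q$ rather than $d$.

**Lemma 8.** *Elimination does not increase $\mathcal D$. For every block $v$,*
$$Z_{e_v}Z_{\tau-e_v}\le2ZZ_\tau.\tag{16}$$
*After any number of eliminations,*
$$\mathcal D\le4\sum_{v=1}^qE_{X\sim\pi_{e_v},\,Y\sim\pi_{\tau-e_v}}\big[\psi\,\Gamma_v(X)\big],\tag{17}$$
*where $X$ and $Y$ are independent.*

*Proof.* Regard $\mathcal D$ as a sum over unordered transitions between states. Transitions along arcs not incident to $u$ contribute the same amount before and after $u$ is eliminated.

Consider a state with head $u$. It has $D+1$ outgoing arcs $\gamma_0,\dots,\gamma_D$ and $D-1$ incoming arcs. Put
$$\phi_i=f(X^{\gamma_i})-f(X),\qquad\rho_i=\rho_{\gamma_i}.$$
Apart from the factor $\text{weight}\cdot\psi/(ZZ_\tau)$, its transitions contribute $\sum_i\phi_i^2/\rho_i$.

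Every transition along a new arc passes through one such state, and joins its neighbours along some $\gamma_i$ and $\gamma_j$. For given $i<j$, this transition occurs for $(D-1)!$ of the $D!$ matchings, unless the new arc is a deleted loop. It is therefore enough to prove the star–mesh inequality
$$\frac1D\sum_{i<j}\frac{(\phi_i-\phi_j)^2}{\rho_i+\rho_j-1+1/D}\le\sum_i\frac{\phi_i^2}{\rho_i}.\tag{18}$$
Put $\chi_i=\phi_i/\rho_i$, so that
$$\phi_i-\phi_j=(\rho_i-1)\chi_i+(\chi_i-\chi_j)-(\rho_j-1)\chi_j.$$
By the Cauchy–Schwarz inequality, the summand on the left of (18) is at most
$$(\rho_i-1)\chi_i^2+\frac D{D+1}(\chi_i-\chi_j)^2+(\rho_j-1)\chi_j^2.$$
Since $\sum_{i<j}(\chi_i-\chi_j)^2\le(D+1)\sum_i\chi_i^2$, the left side of (18) is at most $\sum_i\rho_i\chi_i^2$. This proves (18).

Inequality (16) is trivial if $\tau=e_v$. Otherwise eliminate every block $u\ne v$ with $\tau_u=0$. Within a class of states connected by reversals, the weights are equal and $v$ has a fixed degree $2D$. Each state with head $v$ has $D+1$ transitions to states with another head. Each state with another head has at most $D$ transitions to states with head $v$. So head $v$ carries no more weight than the other heads together. These heads are $\infty$ and, if $\tau=e_a$, also $a$. Each carries total weight $ZZ_\tau$.

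It suffices to prove (17) before any elimination. Pendant arcs then contribute nothing. Any other arc out of the head $v$ moves a one $o$ of $X$ in block $v$, and distinct arcs move distinct ones. We have
$$(f(X)-f(X^\gamma))^2\le2\big(f(X)-\bar f(X-o)\big)^2+2\big(f(X^\gamma)-\bar f(X-o)\big)^2.$$
The two terms on the right contribute equally to $\mathcal D$, by reversal. Thus
$$\mathcal D\le\frac2{ZZ_\tau}\sum_v\sum_{X,Y}w_{e_v}(X)\,w_{\tau-e_v}(Y)\,\psi\,\Gamma_v(X),$$
and (16) gives (17). ∎

*Proof of Proposition 2.* Call a table *typical* if $\beta|k|_\infty\le H$ and $\beta|k|^2\le2qH$. By Lemma 3, (3) and $Z(\beta)\ge N(0)$,
$$\pi(\text{not typical})\le2dq\Lambda e^{-2H}+e^{-qH}\le e^{-H/2}.$$
Since $|k|_\infty\le d$ and $\beta\le H$, it follows that
$$E|k|_\infty\le2H/\beta.\tag{19}$$
Under the hypothesis on the speeds, (12) and (17) give
$$\mathcal D\le16\,\mathcal E(f)\qquad\text{when }\psi=1.\tag{20}$$

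*Proof of (7), (8) and (9).* Take $\tau=e_a$ and eliminate every block except $a$. By (13), an odd number $2D-1$ of arcs join $a$ and $\infty$. Of these, $D$ point away from the head, whether the head is $a$ or $\infty$. Hence reversing a uniformly chosen arc out of $a$ carries the law of the states with head $a$ to that of the states with head $\infty$.

This couples $X\sim\pi_{e_a}$ with $X'\sim\pi$. The reversed arc consists of a trail from $a$ to some block $b$, possibly empty, followed by one pendant arc. Its resistance is at most $q$, by (15). Therefore
$$k(X')=k(X)-e_a+e_b,\qquad E\big[\psi\,(f(X)-f(X'))^2\big]\le q\mathcal D.\tag{21}$$

By (12) and (21),
$$(\log A_a)'=1+E|k|^2-E_{e_a}|k-e_a|^2=2E\,k_b(X').$$
Now (19) gives (7). Taking $\psi=1$ in (21) and using (20), we get
$$E_{e_a}f^2\le2\|f\|^2+32q\mathcal E(f),$$
which gives (8).

For (9), take $\psi=R_a(X)+R_a(Y)$, and write $\mathcal D_a$ for the resulting form. Since $R_a(X)\le R_a(X')+1$,
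$$E_{e_a}[R_af^2]\le2E[(R_a+1)f^2]+2q\mathcal D_a.\tag{22}$$
The construction of the coupling is unaffected if a fixed vector is added to both shifts, since (13) involves only their difference. Adding $-e_v$ shows that $E_{e_a-e_v}R_a\le E_{-e_v}R_a+1$. Hence $\sum_aE_{e_a-e_v}R_a\le d+q\le2d$, and (17) yields
$$\sum_a\mathcal D_a\le12d\sum_vE_{e_v}\Gamma_v\le48d\,\mathcal E(f).$$
As $E[Jf^2]\le4\sum_aE_{e_a}[R_af^2]$, summing (22) over $a$ proves (9).

*Proof of (10).* Take $\tau=0$ and $\psi=1$, and eliminate all blocks. Under the normalized weights, $X$ and $Y$ are independent with law $\pi$. Write $k=k(X)$ and $k'=k(Y)$. The left side of (10) equals
$$\beta E[f(X)^2(|k'|^2-|k|^2)].$$
Define a truncation of $k+k'$ by
$$\zeta_v=(k_v+k_v')\,1\{\beta|k_v+k'_v|\le2H\}\,1\{\beta|k+k'|^2\le8qH\}.$$
It is invariant under reversals.

Suppose that $Y$ is typical. If the second indicator vanishes, then $|k|>|k'|$. If the first vanishes at $v$, then $|k_v|>|k'_v|$. In all cases,
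$$|k'|^2-|k|^2\le-\zeta\cdot(k-k').$$
If $Y$ is not typical, this inequality fails by at most $2d^2$. By independence, such $Y$ add at most $2Hd^2e^{-H/2}\|f\|^2\le\|f\|^2/d$ to the bound.

All remaining arcs are loops at $\infty$. Every original pendant arc is the first or last part of exactly one loop. For a loop $\gamma$, let $\Delta_\gamma$ be the value of $\zeta$ at its first block minus the value at its last block. The difference $k_v-k'_v$ is the number of pendant arcs entering $v$ minus the number leaving $v$. Consequently,
$$\zeta\cdot(k-k')=\sum_\gamma\Delta_\gamma .$$
Reversing $\gamma$ preserves the weight and changes the sign of $\Delta_\gamma$. Using this symmetry before and after the Cauchy–Schwarz inequality, we obtain
$$\Big|E\Big[f(X)^2\sum_\gamma\Delta_\gamma\Big]\Big|
=\frac12\Big|E\sum_\gamma\big(f(X)^2-f(X^\gamma)^2\big)\Delta_\gamma\Big|
\le\sqrt{2\mathcal D}\;\Big(E\Big[f(X)^2\sum_\gamma\rho_\gamma\Delta_\gamma^2\Big]\Big)^{1/2}.\tag{23}$$

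Let $P_v$ be the original number of pendant arcs at $v$. By (15),
$$\sum_\gamma\rho_\gamma\Delta_\gamma^2\le2\sum_vP_v\zeta_v^2+q(4H/\beta)^2.$$
Given $X$ and $Y$, the partitions in the decorations have probabilities proportional to $e^{-2\beta|\nu|}$. Hence
$$E|\nu|=\sum_{i\ge1}\frac i{e^{2\beta i}-1}\le\int_0^\infty\frac{x\,dx}{e^{2\beta x}-1}\le\frac1{2\beta^2}.$$
The set associated with $\nu$ differs from the set of the same charge associated with the empty partition in twice as many points as the side of the Durfee square of $\nu$. This number is at most $2\sqrt{|\nu|}$. Therefore
$$E[P_v\mid X,Y]\le|k_v-k'_v|+3/\beta.$$

When $\zeta_v\ne0$, we have $|k_v-k'_v|\le2H/\beta+2|k'|_\infty$. Also $|\zeta|^2\le8qH/\beta$. Averaging over $Y$ with (19) gives, for every $X$,
$$E\Big[\sum_\gamma\rho_\gamma\Delta_\gamma^2\,\Big|\,X\Big]\le CqH^2/\beta^2.$$
Together with (20) and (23), this proves (10). ∎

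*Proof of Lemma 7.* Take $\beta=H$. Apply (16) with $\tau=e_b$ and $v=a$, and then use (11), (12) and the accuracy of $g=g^{(S)}$. This gives
$$N(e_b-e_a)\,e^{\theta_b-\theta_a}\le Z_{e_b-e_a}\le2Z\,\frac{Z_{e_b}}{Z_{e_a}}\le4N(0)\frac{A_b}{A_a}\le16N(0)\frac{g_a}{g_b}.$$
Since $\log16<3$, the claim follows. ∎
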